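# Plurisubharmonic envelopes and the Calabi–Yau theorem over every non-archimedean field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture on continuity of plurisubharmonic envelopes for ample line bundles on normal projective varieties over an arbitrary non-archimedean field. We deduce the non-archimedean Calabi–Yau theorem for measures on skeleta, with no hypothesis on the ground field and without resolution of singularities. We also prove that an upper semicontinuous metric is a decreasing limit of Fubini–Study metrics if and only if it is subharmonic on curves. The main new tool is a Harnack inequality on Berkovich spaces.

## 1. Introduction

Gubler's guide [Gu] freed the foundations of tropical geometry from restrictions on the valued ground field. The central existence theorem for metrics and measures on tropical skeleta, the non-archimedean Calabi–Yau theorem, has remained subject to such restrictions. The obstacle is the envelope conjecture.

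Let $K$ be a complete non-archimedean field, possibly trivially valued. A *variety* is a reduced separated $K$-scheme of finite type and of pure dimension. Let $X$ be a projective variety of dimension $n\ge1$ with an ample line bundle $L$.

We write metrics on $L^{\rm an}$ additively, so that in a local trivialization they are functions. Upper semicontinuous (usc) metrics may take the value $-\infty$, and $u^*$ denotes usc regularization. A *Fubini–Study (FS) metric* has the form
$$m^{-1}\max_i(\log|s_i|+\lambda_i),$$
with $\lambda_i\in\mathbb R$ and finitely many $s_i\in H^0(X,mL)$ without common zero. A metric is *psh* if it is the limit of a decreasing net of FS metrics; we allow the limit $-\infty$. Continuous psh metrics are the semipositive metrics of Arakelov geometry. The *envelope* of a continuous metric $\phi$ is
$$P(\phi)=\sup\{\psi:\ \psi\text{ is FS},\ \psi\le\phi\}.$$
The envelope conjecture [BE, BGM, BJ] predicts that $P(\phi)$ is continuous when $X$ is normal.

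### Previous results

The conjecture was known in the following cases.

- Smooth curves, by Thuillier's work [Th]; see [GJKM].
- Smooth varieties over discretely or trivially valued fields of residue characteristic $0$, by Boucksom–Favre–Jonsson [BFJ16] and Boucksom–Jonsson [BJ].
- Smooth varieties over discretely valued fields of residue characteristic $p$, *assuming resolution of singularities for models*. This is due to Gubler–Jell–Künnemann–Martin [GJKM] in equal characteristic, for varieties defined over function fields, with an unconditional result for surfaces. In mixed characteristic it is due to Fang–Gubler–Künnemann [FGK].
- Geometrically unibranch varieties over discretely or trivially valued fields of residue characteristic $0$, by Wu [Wu].
- Unibranch varieties over algebraically closed, trivially valued fields, by Fang–Han–Xia [FHX].

The Calabi–Yau theorem was proved over discretely valued fields of residue characteristic $0$ in [BFJ15, BGJKM]. The papers above give versions of it under their respective hypotheses.

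### New results

**Theorem A.** *Over any $K$, the following are equivalent.*

1. *The normalization $X^\nu\to X$ induces a bijection of Berkovich spaces.*
2. *$P(\phi)$ is continuous for every continuous metric $\phi$ on $L$.*
3. *For every nonempty family of psh metrics $v_j$ on $L$ that is bounded above, $(\sup_j v_j)^*$ is psh.*

*In particular, (2) and (3) hold if $X$ is normal, or geometrically unibranch.*

This settles the conjecture over $\mathbb Q_p$, $\mathbb C_p$, $\mathbb F_q((t))$ and all densely valued fields. To my knowledge it is new even for $\mathbb P^3$ over $\mathbb Q_p$.

**Theorem B.** *Let $K$ and $X$ be arbitrary. For a usc metric $v$ on $L$, the following are equivalent.*

1. *$v$ is psh.*
2. *$v$ is classically psh in the sense of Gubler–Rabinoff [GR].*
3. *For every complete, algebraically closed, nontrivially valued extension $F/K$ and every morphism $C\to X_F$ from a smooth projective curve, the pullback of $v$ is subharmonic.*

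Defining plurisubharmonicity through curves was suggested in [BFJ16] and carried out in [GR], where agreement with semipositivity is proved for piecewise linear functions. Wu [Wu] compares local and global definitions that both presuppose approximability. To my knowledge, Theorem B is new over every field when $n\ge2$.

For a transcendence basis $f=(f_1,\dots,f_n)$ of $K(X)$, let $\Sigma(f)\subset X^{\rm an}$ be the set of absolute values on $K(X)$ satisfying
$$\Big|\sum a_\alpha f^\alpha\Big|=\max_\alpha|a_\alpha||f^\alpha|\qquad(a_\alpha\in K).$$
This is the preimage of the skeleton $\mathbb R^n$ of the torus $\mathbb G_m^n$. Call a set *skeletal* if it is a finite union of compact subsets of sets $\Sigma(f)$.

Dual complexes of snc models are skeletal. On a face, take for $f$ the equations of all but one of the components through the stratum, together with lifts of a transcendence basis of the stratum.

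**Theorem C.** *Let $X$ be normal and geometrically integral, over any $K$. Let $\mu$ be a positive Radon measure of mass $(L^n)$ supported in a skeletal set. Then there is a continuous psh metric $\psi$ on $L$ with $(dd^c\psi)^n=\mu$.*

For uniqueness up to an additive constant, see Yuan–Zhang [YZ].

### Method

The earlier proofs in higher dimension use multiplier ideals or test ideals. We replace them by the Harnack inequality of §3. It shows that convolution with a small polydisc, an operation going back to [Ber90], makes envelopes continuous (§4).

Sections 5 and 6 globalize this and treat singularities. Traces under finite projections were used for that purpose by Fornaess–Narasimhan [FN], and in the non-archimedean setting by Wu [Wu]. The Stein factorization of an alteration is used as in [FHX]. Theorem B follows from an energy estimate on generic curves, modelled on Błocki's uniqueness argument as used in [YZ]. Theorem C follows by the variational method of [BFJ15].

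## 2. Preliminaries

We often use Dini's lemma in this form: if usc functions $v_j$ on a compact space decrease to $v$, and $g>v$ is lower semicontinuous (lsc), then $v_j<g$ for large $j$. Note that $P(\phi)$ is always lsc.

Call $K$ *full* if it is algebraically closed and $|K^\times|=\mathbb R_{>0}$. Every $K$ has a full complete extension.

Over a full field, a function on an analytic domain $\Omega$ is *elementary* if it equals $m^{-1}\log\max_i|f_i|$ for finitely many $f_i\in\mathcal O(\Omega)$ without common zero. Elementary functions include the constants. They are stable under sums, maxima, positive rational multiples and pullback. A function is *approximable* if it is locally the limit of a decreasing net of elementary functions. We use the same words for metrics.

Besides basic Berkovich theory and de Jong's alterations [dJ], we use the following results.

**(F1)** *Over a full field, a locally elementary metric on $L$ is a uniform limit of FS metrics.*

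Indeed, a multiple of it is locally the pullback of the standard metric of $\mathcal O(1)$ under a morphism to projective space. So that multiple is piecewise linear and semipositive at each point. By [GM, §§2–3] it is induced by a nef model, and [BE, Theorem 7.8] applies.

**(F2)** *Potential theory on smooth curves* [Th, Chapter 3]. Subharmonicity is local, holds for $\log|f|$, and is preserved by sums, maxima and decreasing nets. A subharmonic function attains its maximum over an affinoid domain on the Shilov boundary, and it is constant on a connected projective curve. On a connected curve it is either identically $-\infty$ or finite on a dense set. In the latter case its Laplacian is a positive current.

**(F3)** [BGM, Theorem B]. For continuous psh metrics put
$$E(\psi,\theta)=\frac1{n+1}\sum_{j=0}^n\int(\psi-\theta)\,(dd^c\psi)^j\wedge(dd^c\theta)^{n-j}.$$
This is increasing in $\psi$ and continuous for uniform convergence. Suppose that $X$ is geometrically reduced and that all envelopes on $L$ are continuous. Then, for continuous $\phi$ and $g$,
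$$\int(\phi-P(\phi))\,(dd^cP(\phi))^n=0,\qquad \frac{d}{dt}\Big|_{t=0}E(P(\phi+tg),\theta)=\int g\,(dd^cP(\phi))^n.$$

**Lemma 2.1.**

(a) *A usc metric $v$ is psh if and only if $v\le P(\phi)$ for all continuous $\phi\ge v$.*

(b) *$P(\phi)$ is the supremum of the metrics $m^{-1}(\log|s|+\lambda)\le\phi$, where $s\in H^0(X,mL)$.*

(c) *$P$ commutes with pullback to $(X_F)_{\rm red}$, for every complete extension $F/K$.*

*Proof.* (a) Necessity is Dini's lemma. Conversely, let $\phi>v$ be continuous, and choose $\varepsilon>0$ with $v\le\phi-2\varepsilon$. Then $v<P(\phi-\varepsilon)$, so compactness gives an FS metric $\psi$ with $v<\psi<\phi$. Hence the FS metrics $>v$ form a downward directed family with infimum $v$.

(b) Take maxima with a fixed FS metric $\le\phi$.

(c) One inequality is clear. For the other, let $\chi=m^{-1}(\log|s|+\lambda)\le\phi$ on $(X_F)_{\rm red}$. After replacing $s$ by a power, it lifts to $X_F$.

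For $x\in X^{\rm an}$ let $\|\cdot\|_x$ be the norm of $\mathscr H(x)\hat\otimes_KF$, and put
$$\chi_k(x)=(km)^{-1}\log\|s^k\|_x+\lambda/m.$$
Given $\alpha<1$, write $s^k=\sum s_j\otimes c_j$, with sections $s_j$ over $K$ and with $c_j\in F$ that are $\alpha$-orthogonal over $K$. Then
$$\alpha\max_j|c_j||s_j(x)|\le\|s^k\|_x\le\max_j|c_j||s_j(x)|.$$
Letting $\alpha\to1$ shows that $\chi_k$ is usc, and that $\chi_k\le\phi+\varepsilon$ implies $\chi_k\le P(\phi)+\varepsilon$.

By the spectral radius formula, $\chi_{2^j}(x)$ decreases to the maximum of $\chi$ on the fibre over $x$. This is at most $\phi(x)$. Dini's lemma now gives $\chi\le P(\phi)$. ∎

## 3. A Harnack inequality

In this section $K$ is arbitrary, and $\|\cdot\|_V$ denotes the supremum norm on $V$.

**Definition.** A point $x$ of the analytification of a variety is a *Harnack point* if, for every affinoid neighbourhood $V$ of $x$ and every $\gamma\in(0,1)$, there is a neighbourhood $U\subset V$ of $x$ such that
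$$\|f\|_U\le|f(x)|^\gamma\,\|f\|_V^{1-\gamma}\qquad\text{for all }f\in\mathcal O(V).$$

It suffices to check this for a basis of neighbourhoods $V$. If $h=m^{-1}\max_i(\log|f_i|+\lambda_i)$ satisfies $h\le M$ on $V$, then
$$h-M\le\gamma\,(h(x)-M)\quad\text{on }U.\tag{3.1}$$
The set $U$ does not depend on $h$. Consequently, **the supremum of any bounded-above family of such functions on $V$ is usc at $x$.**

**Lemma 3.1.** *Let $\pi:Y'\to Y$ be a dominant, generically finite morphism of integral varieties. Let $y'\in Y'^{\rm an}$ lie over the generic point, and put $y=\pi(y')$. Then $\pi$ maps neighbourhoods of $y'$ to neighbourhoods of $y$. Moreover, $y'$ is Harnack if and only if $y$ is.*

*Proof.* We may assume that $\pi$ is finite and flat. There are arbitrarily small affinoid neighbourhoods $V'$ of $y'$ and $V$ of $y$ such that $V'\to V$ is finite locally free of some rank $d\ge1$, with $y'$ the only point over $y$.

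If $U'\subset V'$ is an open neighbourhood of $y'$, then $\pi(U')$ contains the neighbourhood $V\setminus\pi(V'\setminus U')$ of $y$. This proves the first assertion. It also shows that $y$ is Harnack if $y'$ is.

Conversely, let $y$ be Harnack, and choose $U$ for $(V,\gamma)$. Let $T^d+a_1T^{d-1}+\dots+a_d$ be the characteristic polynomial of $f\in\mathcal O(V')$. For $z\in V$,
$$\max_k|a_k(z)|^{1/k}=\max\{|f(z')|:\ z'\in V',\ \pi(z')=z\}.$$
Thus $|a_k(y)|\le|f(y')|^k$ and $\|a_k\|_V\le\|f\|_{V'}^k$. The Harnack inequality for the $a_k$ gives the one for $f$ on $V'\cap\pi^{-1}(U)$. ∎

Let $\partial^{[\alpha]}$ be the Hasse derivatives on $\mathbb A^n$, defined by $f(z+t)=\sum\partial^{[\alpha]}f(z)\,t^\alpha$. For $r>0$, call $y\in\mathbb A^{n,\rm an}$ *$r$-thick* if
$$r^{|\alpha|}\,|\partial^{[\alpha]}f(y)|\le|f(y)|\qquad\text{for all polynomials }f\text{ and all }\alpha.$$
A thick point lies over the generic point, because some Hasse derivative of a nonzero polynomial is a nonzero constant. Every point of the skeleton of $\mathbb G_m^n$ is thick.

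**Theorem 3.2.** *Thick points are Harnack points.*

*Proof.* We use induction on $n$; the case $n=0$ is trivial. Write $\mathbb A^n=B\times\mathbb A^1$, with last coordinate $t$. Let $y$ be $r$-thick. Its image $b\in B^{\rm an}$ is $r$-thick, hence Harnack. Fix an affinoid neighbourhood $V$ of $y$ and $\gamma\in(0,1)$.

*Step 1: a lift of positive radius.* Let $\mathbf C$ be the completed algebraic closure of $\mathscr H(b)$. Lift $y$ to $\bar y\in\mathbb A^{1,\rm an}_{\mathbf C}$. By density, $r^i|\partial_t^{[i]}f(y)|\le|f(y)|$ for all $f\in\mathscr H(b)[t]$. So if $\bar y$ is a point $c\in\mathbf C$, then the Gauss point of the disc with centre $c$ and radius $r$ is also a lift of $y$. We may therefore assume that $\bar y$ has radius $\rho>0$.

*Step 2: the inequality in the fibre.* Consider domains
$$A=\{|t-c_0|\le R_0,\quad |t-c_j|\ge R_j\ \ (1\le j\le k)\}$$
with
$$\max(R_j,|c_j-c_0|)<R_0,\qquad |c_i-c_j|>\max(R_i,R_j)\qquad(i,j\ge1,\ i\ne j).\tag{3.2}$$
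Functions on $A$ have Mittag-Leffler expansions [FP, §2.2]:
$$f=\sum_{i\ge0}a_{0i}(t-c_0)^i+\sum_{j\ge1}\sum_{i<0}a_{ji}(t-c_j)^i,\qquad \|f\|_A=\max_{j,i}|a_{ji}|R_j^i.\tag{3.3}$$

The preimage of the interior of $V$ contains a family of such domains $A(\delta)$, $0<\delta\le\delta_0$, whose defining inequalities are strict at $\bar y$:

- If $\bar y$ has type 2 or 3, it is the Gauss point of a disc with some centre $c_0$ and radius $\rho$. Take $R_0=\rho e^\delta$ and $R_j=\rho e^{-\delta}$. Here the $c_j$ represent finitely many distinct maximal open subdiscs, including all those not contained in the given neighbourhood.
- If $\bar y$ has type 4, take the closed disc of radius $\rho e^\delta$ containing it.

By (3.3), $\log\|f\|_{A(\delta)}$ is convex in $\delta$. It tends to $\log|f(\bar y)|$ as $\delta\to0$, since the Shilov points of $A(\delta)$ tend to $\bar y$. Hence $A=A((1-\gamma)\delta_0)$ satisfies
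$$\|f\|_A\le|f(y)|^\gamma\|f\|_V^{1-\gamma}\qquad(f\in\mathcal O(V)).\tag{3.4}$$

*Step 3: spreading out.* The algebraic closure of $K(B)$ is dense in $\mathbf C$. Without changing $A$, we may therefore take its centres $c_j$ algebraic over $K(B)$. They are then regular functions on an integral variety $B'$ that is generically finite over $B$, with $K(B')\subset\mathbf C$. Let $b'\in B'^{\rm an}$ and $y'\in(B'\times\mathbb A^1)^{\rm an}$ be the points induced by $\bar y$. By Lemma 3.1, $b'$ is Harnack.

For $N\subset B'^{\rm an}$, let $A_N$ be the subset of $(B'\times\mathbb A^1)^{\rm an}$ over $N$ defined by the inequalities of $A$. Take $N$ to be a small affinoid neighbourhood of $b'$. Then (3.2) holds throughout $N$. Also $A_N$ maps into $V$, since these compact sets shrink to the fibre $A_{b'}$, which is the image of $A$.

Choose $U\subset N$ for $(b',N,\gamma)$. We claim that
$$\|g\|_{A_U}\le\|g\|_{A_{b'}}^\gamma\,\|g\|_{A_N}^{1-\gamma}\qquad(g\in\mathcal O(A_N)).\tag{3.5}$$
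The differences $c_i-c_j$ with $1\le i<j$ are units on $N$. By partial fractions, finite sums of the form (3.3) with $a_{ji}\in\mathcal O(N)$ are therefore dense in $\mathcal O(A_N)$. For such a sum, apply the Harnack inequality to each $a_{ji}$, and apply the norm formula in (3.3) in each fibre. This proves (3.5).

Combining (3.4) and (3.5) gives
$$\|f\|_{A_U}\le|f(y)|^{\gamma^2}\|f\|_V^{1-\gamma^2}.$$
The set $A_U$ is a neighbourhood of $y'$, so its image is a neighbourhood of $y$ by Lemma 3.1. As $\gamma$ was arbitrary, $y$ is Harnack. ∎

## 4. Local regularization on smooth varieties

In §§4–6 the field $K$ is full, except in Corollary 6.3.

**Proposition 4.1.** *Let $Y$ be a smooth variety and $\Omega\subset Y^{\rm an}$ an open set. Let $u$ be the supremum of a nonempty family of elementary functions on $\Omega$, and assume that $u$ is locally bounded above. Then $u^*$ is approximable. For finitely many such suprema $u_i$, we have $(\sum u_i)^*=\sum u_i^*$.*

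*Proof.* Fix $b\in\Omega$. Choose an integral Zariski neighbourhood $Y_0$ of $b$ and an étale map $q:Y_0\to\mathbb A^d$. The projection
$$\{(x,t,x'):\ q(x')=q(x)+t\}\longrightarrow Y_0\times\mathbb A^d$$
is étale. It induces an isomorphism of completed residue fields at the diagonal point $(b,0,b)$. By [Ber93, Theorem 3.4.1], it is an analytic local isomorphism there. We obtain an affinoid neighbourhood $V$ of $b$, a closed polydisc $D$ of some radius $r_0$, and a morphism
$$\Phi:V\times D\to\Omega,\qquad\Phi(x,0)=x,\qquad q(\Phi(x,t))=q(x)+t.$$

For $x\in V$ and $0<r\le r_0$, let $x_r$ be the image under $\Phi$ of the Gauss point of radius $r$ in the fibre over $x$. If $\Phi^*f=\sum f_\alpha t^\alpha$, then
$$|f(x_r)|=\max_\alpha|f_\alpha(x)|\,r^{|\alpha|}.\tag{4.1}$$
The map $x\mapsto x_r$ is continuous, and $x_r\to x$ as $r\to0$.

For a polynomial $g$ we have $|g(q(x_r))|=\max_\alpha r^{|\alpha|}|\partial^{[\alpha]}g(q(x))|$. Since $\partial^{[\alpha]}\partial^{[\beta]}$ is an integer multiple of $\partial^{[\alpha+\beta]}$, the point $q(x_r)$ is $r$-thick. By Theorem 3.2 and Lemma 3.1, $x_r$ is Harnack. Hence $u$ is usc at $x_r$, and the function $u_r(x):=u(x_r)$ is usc on $V$.

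If $h$ is elementary on $\Omega$, then $x\mapsto h(x_r)$ is elementary on $V$. Indeed, $h$ is bounded below on $V$ and $\|f_\alpha\|_Vr^{|\alpha|}\to0$, so only finitely many terms of (4.1) matter. Thus $u_r$ is also a supremum of elementary functions. It is therefore continuous, and by Dini's lemma it is a uniform limit of elementary functions.

By (4.1), $u_r\ge u$ and $u_r$ increases with $r$. Continuity gives $u_r\ge u^*$ on the interior of $V$. Since $x_r\to x$, it follows that
$$u_r\downarrow u^*\quad\text{as }r\downarrow0\tag{4.2}$$
on the interior of $V$. Choose $r_k\downarrow0$ and elementary $h_k$ with $u_{r_k}+2^{-k}\le h_k\le u_{r_k}+2^{1-k}$. Then $h_k\downarrow u^*$.

Finally, $\sum u_i$ is again a supremum of elementary functions, so (4.2) gives the additivity statement. ∎

## 5. Traces

Let $p:X\to\mathbb P^n$ be finite. Choose a finite normal extension of $K(\mathbb P^n)$ into which the function fields of all components of $X$ embed, and let $G$ be its automorphism group. Let $\rho:T\to\mathbb P^n$ be the normalization in this extension. Let $\pi_1,\dots,\pi_N:T\to X$ be all the morphisms over $\mathbb P^n$.

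The group $G$ permutes the $\pi_i$. It acts transitively on the fibres of $\rho^{\rm an}$, because $T/G\to\mathbb P^n$ is finite and radicial. In particular, the points $\pi_i(z)$ exhaust $p^{-1}(\rho(z))$.

Let $W\subset\mathbb P^{n,\rm an}$ be open, and let $V$ be open and closed in $p^{-1}(W)$. For a function $v$ on $V$, define its trace on $W$ by
$$(\operatorname{Tr}_Vv)(\rho(z))=\sum_{i:\ \pi_i(z)\in V}v(\pi_i(z)).$$
The trace commutes with monotone limits. It preserves continuity and upper semicontinuity, since $\rho^{\rm an}$ is a quotient map.

*The trace also preserves elementary functions.* Given $m^{-1}\log\max_j|f_j|$, consider the polynomial
$$\prod_{i:\ \pi_i(z)\in V}\Big(\sum_jf_j(\pi_i(z))\,Z_j\Big)$$
in variables $Z_j$. Its coefficients are $G$-invariant analytic functions on $\rho^{-1}(W)$, so a fixed power of each descends to $W$. Multiplicativity of the Gauss norm gives the claim.

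Each $x\in X^{\rm an}$ has arbitrarily small neighbourhoods $V$ of the above kind such that $V\cap p^{-1}(p(x))=\{x\}$ and the number of terms in the trace is constant.

**Definition.** A usc metric $v$ on $L$ is *admissible* if:

- it is approximable on the smooth locus of $X$; and
- $\operatorname{Tr}_Vv$ is approximable for all $(p,W,V)$ as above, whenever $L$ is trivialized on a Zariski open set containing $V$.

Psh metrics are admissible. If the pullback of a usc metric $v$ to $X^\nu$ is admissible, then so is $v$, because the $\pi_i$ factor uniquely through $X^\nu$.

**Proposition 5.1.** *Let $X$ be normal, and let $u$ be the supremum of a nonempty bounded-above family of FS metrics. Then $u^*$ is admissible.*

*Proof.* We may assume that the family is stable under finite maxima. The first condition follows from Proposition 4.1.

Let $Y$ be smooth, projective and connected, and let $\pi:Y\to X$ map onto a component of $X$. We first show that
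$$(\pi^*u)^*=\pi^*(u^*).\tag{5.1}$$
The inequality $\le$ is clear. For the converse, let $Y\to X'\to X$ be the Stein factorization. By Proposition 4.1, $(\pi^*u)^*$ is approximable.

The fibres of $Y\to X'$ are geometrically connected, and $\pi^*L$ is trivial on them. After extending the field, any two points of a fibre are joined by a chain of projective curves in that fibre. By (F2), $(\pi^*u)^*$ is constant on the fibres of $Y^{\rm an}\to X'^{\rm an}$. It therefore descends to a usc metric on $X'$ that dominates the pullback of $u$.

The map $X'^{\rm an}\to X^{\rm an}$ is open. Indeed, as above, the analytification of a normal integral variety is the quotient by a finite group of the analytification of its normalization in a normal extension. Usc regularization commutes with pullback by open continuous maps. This proves (5.1).

Now fix $(p,W,V)$. The function $\operatorname{Tr}_Vu$ is a supremum of elementary functions and is locally bounded above. So $(\operatorname{Tr}_Vu)^*$ is approximable by Proposition 4.1. It suffices to prove that it equals $\operatorname{Tr}_V(u^*)$, and the inequality $\le$ is clear.

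By [dJ], there is a surjection $Y\to T$ with $Y$ smooth, projective and connected. Denote the composite maps again by $\rho$ and $\pi_i$. Locally on $\rho^{-1}(W)\subset Y^{\rm an}$, the set $I$ of indices in the trace is constant. Additivity in Proposition 4.1 and (5.1) give
$$(\operatorname{Tr}_Vu)^*\circ\rho\ \ge\ \Big(\sum_{i\in I}u\circ\pi_i\Big)^*=\sum_{i\in I}u^*\circ\pi_i=\operatorname{Tr}_V(u^*)\circ\rho.\qquad∎$$

## 6. The comparison theorem

**Lemma 6.1.** *Let $\phi$ be a continuous metric and $\Omega\subset X^{\rm an}$ an open set. Let $h$ be an elementary metric on a neighbourhood of $\overline\Omega$. If $h\le\phi$ on $\Omega$ and $h<P(\phi)$ on $\partial\Omega$, then $h\le P(\phi)$ on $\Omega$.*

*Proof.* By compactness there is an FS metric $\psi\le\phi$ with $\psi>h$ near $\partial\Omega$. Consider the metric equal to $\max(h,\psi)$ on $\Omega$ and to $\psi$ elsewhere. It is locally elementary and at most $\phi$. By (F1), it is at most $P(\phi)$. ∎

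**Theorem 6.2.** *On any projective variety over a full field, admissible metrics are psh.*

*Proof.* Let $v$ be admissible, let $\phi\ge v$ be continuous, and put $u=P(\phi)$. By Lemma 2.1(a) we must show that $v\le u$. Suppose not. Let $Z$ be the smallest Zariski closed set with $\{v>u\}\subset Z^{\rm an}$, and let $Z_0$ be an irreducible component of $Z$.

*Step 1: localization.* There is a Zariski open set $X_0$ meeting $Z_0$ with one of the following properties.

(a) $X_0$ is smooth.

(b) There is a finite map $p:X\to\mathbb P^n$ such that $p^{-1}(p(x))\cap X_0^{\rm an}=\{x\}$ for every $x\in(Z\cap X_0)^{\rm an}$.

If $\dim Z_0=n$, we can achieve (a). Otherwise, a general linear projection $p$ is finite on $X$ and maps $Z_0$ birationally onto its image. Then $Z_0$ is a component of $p^{-1}(p(Z_0))$. To achieve (b), remove the other components of this set and of $Z$, and remove the locus where $Z_0\to p(Z_0)$ is not an isomorphism.

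After shrinking, $X_0=\{s\ne0\}$ for some $s\in H^0(X,kL)$. Scale $s$ so that $\ell=k^{-1}\log|s|\le\phi$, and fix an FS metric $\theta_0\le\phi$. Then $\ell\le u$ and $\theta_0\le u$.

By minimality of $Z$, the set $X_0^{\rm an}$ meets $\{v>u\}$. So for small rational $\varepsilon>0$, the metric
$$v'=(1-2\varepsilon)v+\varepsilon\ell+\varepsilon\theta_0\le\phi$$
satisfies $M:=\max(v'-u)>0$. The set $S$ where this usc function attains its maximum is compact. It is contained in $X_0^{\rm an}\cap\{v>u\}$.

*Step 2: local replacement.* We claim that each $x\in S$ has an open neighbourhood $V\subset X_0^{\rm an}$ carrying a decreasing limit $w$ of elementary metrics, such that $w'=(1-2\varepsilon)w+\varepsilon\ell+\varepsilon\theta_0$ satisfies
$$w'-u\le M\ \text{ on }V,\quad\text{with equality exactly on }S\cap V.\tag{6.1}$$

In case (a), take $w=v$.

In case (b), trivialize $L$ near $x$. Choose $V$ as in §5, with $x$ alone in its fibre and with a constant number $D$ of terms in the trace. Put
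$$w=D^{-1}(\operatorname{Tr}_Vv)\circ p.$$
This function is approximable. By (b), $w=v$ on $Z^{\rm an}\cap V$, so (6.1) holds on that set.

Now let $z\to x$ with $z\notin Z^{\rm an}$. One term of the trace is $v(z)\le u(z)$. The other $D-1$ terms are values of $v$ at points tending to $x$. Since $v$ is usc and $u$ is lsc,
$$\limsup\,(w-u)(z)\le(1-1/D)\,(v-u)(x).$$
Therefore
$$\limsup\,(w'-u)(z)\le M-(1-2\varepsilon)\,(v-u)(x)/D<M.$$
Shrinking $V$ proves the claim.

In both cases $w'$ is usc and $w'(x)=v'(x)\le\phi(x)$. So we may also arrange that
$$w'\le\phi+M/2\quad\text{on }V.\tag{6.2}$$

*Step 3: isolating the maximum.* Cover $S$ by finitely many open sets $\Omega_i$, each relatively compact in a set $V_i$ from Step 2. We claim that there is an FS metric $\theta$ such that all maximum points of $(\theta-\theta_0)|_S$ lie in a single $\Omega_i$.

Choose compact sets $S_i\subset S\cap\Omega_i$ that cover $S$. The compact set $\bigcup_iS_i\times(S\setminus\Omega_i)$ misses the diagonal, and the functions $\theta-\theta_0$ separate points of $X^{\rm an}$. Hence there are FS metrics $\theta_1,\dots,\theta_e$ such that every fibre of
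$$(\theta_j-\theta_0)_j:S\to\mathbb R^e$$
lies in some $\Omega_i$.

Almost every linear form has a unique maximum point on the compact image of this map, because its support function is differentiable almost everywhere. Choose such a form with positive coefficients $\lambda_j$ of sum $1$. For some $i$, its maximum over $S$ exceeds its maximum over $S\setminus\Omega_i$. This persists for nearby rational $\lambda_j$, and $\theta=\sum\lambda_j\theta_j$ proves the claim.

*Step 4: contradiction.* Write $\Omega,V,w'$ for the data with this index $i$. Add a constant to $\theta$ so that $g=\theta-\theta_0$ has maximum $0$ on $S$. It is attained at some $x_0\in S\cap\Omega$, and $g<0$ on $S\cap\partial\Omega$.

For rational $\delta\in(0,\varepsilon)$, the metric
$$w''=w'+\delta g=(1-2\varepsilon)w+\varepsilon\ell+(\varepsilon-\delta)\theta_0+\delta\theta$$
is a decreasing limit of elementary metrics on $V$. The compact set $\partial\Omega\cap\{g\ge0\}$ misses $S$. By (6.1) and (6.2), for small $\delta$ there is thus an $M'<M$ with
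$$w''<u+M'\ \text{ on }\partial\Omega,\qquad w''<\phi+M'\ \text{ on }\overline\Omega.$$
By Dini's lemma, some elementary $h\ge w''$ satisfies the same inequalities. Lemma 6.1 gives $h-M'\le u$ on $\Omega$. But $h(x_0)\ge w''(x_0)=u(x_0)+M$, a contradiction. ∎

Combining this with Lemma 2.1(a) and (c) gives the following.

**Corollary 6.3.** *Let $K$ be arbitrary, let $F/K$ be full, and let $\widetilde X$ be the normalization of $(X_F)_{\rm red}$. A usc metric on $L$ whose pullback to $\widetilde X$ is admissible is psh.*

## 7. Proof of Theorem A

**(1)⇒(2).** First let $X$ be normal. Choose a full extension $F/K$, and put $X'=(X_F)_{\rm red}$. Normal schemes are geometrically unibranch, and this property is preserved by field extension [EGA, §6.15]. So the normalization $\nu:\widetilde X\to X'$ is radicial, and $\nu^{\rm an}$ is a homeomorphism.

Let $u$ be the envelope of the pullback of $\phi$ to $X'$. By Proposition 5.1, $\nu^*(u^*)=(\nu^*u)^*$ is admissible. Hence $u^*$ is psh by Theorem 6.2. Since $u^*\le\phi$, Lemma 2.1(a) gives $u^*\le u$, so $u$ is continuous. By Lemma 2.1(c), $u$ is the pullback of $P(\phi)$ under the quotient map $X'^{\rm an}\to X^{\rm an}$. Thus $P(\phi)$ is continuous.

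Now assume only (1). The envelope of $\phi$ on $X^\nu$ is continuous and psh. It descends to a continuous metric $v$ on $X$ with $P(\phi)\le v\le\phi$. The pullback of $v$ to $\widetilde X$ is psh, so $v$ is psh by Corollary 6.3. Hence $v=P(\phi)$.

**(2)⇔(3)** (compare [BE, Lemma 7.30]). Assume (2), and let $\phi\ge(\sup v_j)^*$ be continuous. Then $v_j\le P(\phi)$ for all $j$, so $(\sup v_j)^*\le P(\phi)$. Lemma 2.1(a) gives (3). Conversely, (3) implies that $P(\phi)^*$ is psh, so $P(\phi)^*\le P(\phi)$.

**(3)⇒(1)** (compare [BJ, Theorem 5.12] for trivial valuations). Let $\psi$ be an FS metric on the pullback of $L$ to $X^\nu$. Choose a section $c$ of some $kL$ that lies in the conductor ideal and vanishes identically on no component. Choose $\lambda$ with $\log|c|+\lambda\le k\psi$.

For sufficiently divisible $j$, the metric $(j\psi+\log|c|+\lambda)/(j+k)$ is defined by sections on $X$, so it is psh on $X$. By (3), the regularized supremum of these metrics is psh. Its pullback $v$ to $X^\nu$ equals $\psi$ outside $\{c=0\}$. Hence $v\ge\psi$, by upper semicontinuity.

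On a small affinoid neighbourhood of any point, $v$ attains its maximum on the Shilov boundary, because FS metrics do. This boundary misses $\{c=0\}$, so $v\le\psi$ by continuity of $\psi$. Thus every FS metric on $X^\nu$ descends to $X^{\rm an}$. Differences of FS metrics separate points, so (1) follows. ∎

## 8. Proof of Theorem B

Classically psh functions include $\log|f|$ and are stable under maxima, decreasing nets, pullback and field extension. On smooth curves they are the subharmonic functions [GR]. This gives (1)⇒(2)⇒(3).

For the converse we need two lemmas. In both, $K$ is full and $X$ is integral. Mixed Monge–Ampère measures of FS metrics then have finite support.

**Lemma 8.1.** *Let $\theta_1,\dots,\theta_{n-1}$ be FS metrics. There are a full extension $F/K$, finitely many finite maps $C_i\to X_F$ from smooth connected projective curves, and numbers $a_i>0$, with the following property. For every FS metric $\theta$ on $L$,*
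$$dd^c\theta\wedge dd^c\theta_1\wedge\dots\wedge dd^c\theta_{n-1}=\sum_ia_i\,(C_i^{\rm an}\to X^{\rm an})_*\,dd^c(\theta|_{C_i}).$$

*Proof.* For $n=1$, take the normalization. For $n>1$, write $m\theta_1=\log\max_j|s_j|$. Take a full extension $F$ containing elements $T_j$ of norm $1$ whose residues are algebraically independent over the residue field of $K$. Put $\sigma=\sum T_js_j$.

Let $\Theta=dd^c\theta\wedge dd^c\theta_2\wedge\dots\wedge dd^c\theta_{n-1}$, and let $g$ be a model function over $K$. The Poincaré–Lelong formula [CLD] on $X_F$ gives
$$m\int g\,dd^c\theta_1\wedge\Theta-\int_{\operatorname{div}\sigma}g\,\Theta=\int(m\theta_1-\log|\sigma|)\,dd^cg\wedge\Theta.$$
Choose a model over $K^\circ$ with reduced special fibre that determines $g$ and all the FS metrics. The measure on the right is supported at points reducing to generic points of the special fibre of its base change. By the choice of the $T_j$, the reduction of $\sigma$ vanishes at none of these generic points. So the right side is zero.

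Model functions are dense in $C^0(X^{\rm an})$. Hence $m\,dd^c\theta_1\wedge\Theta$ is the pushforward of the measure $\Theta$ on the cycle $\operatorname{div}\sigma$. Apply induction to the components of this cycle. ∎

**Lemma 8.2.** *Let $v$ satisfy condition (3) of Theorem B, and let $\psi,\omega$ be FS metrics. Put $w=\max(v-\psi,0)$ and*
$$I_k=\int w\,(dd^c\omega)^k\wedge(dd^c\psi)^{n-k}.$$
*Then, for $0\le k<n$,*
$$I_{k+1}\le I_k+\big(2(L^n)\sup|\omega-\psi|\cdot I_k\big)^{1/2}.$$

*Proof.* First let $X$ be a smooth curve. Choose a skeleton $\Gamma$ with a vertex set containing the supports of $dd^c\psi$ and $dd^c\omega$. Then $h=\omega-\psi$ is affine on the edges and factors through the retraction to $\Gamma$. On such functions we have the positive semidefinite form
$$\langle f,g\rangle=\int_\Gamma f'g'=-\int f\,dd^cg.$$

Let $\bar w\ge0$ be the function of this kind that agrees with $w$ at the vertices. The metric $\psi+w=\max(v,\psi)$ is subharmonic. Testing its positive curvature current against $\bar w$ gives
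$$\int w\,dd^c\bar w+\int\bar w\,dd^c\psi\ge0.$$
Both measures are supported on the vertices, so this says $\langle\bar w,\bar w\rangle\le I_0$. Moreover $I_1-I_0=-\langle\bar w,h\rangle$ and $\langle h,h\rangle\le2\deg L\cdot\sup|h|$. The Cauchy–Schwarz inequality proves the case of a curve.

In general, apply Lemma 8.1 to $k$ copies of $\omega$ and $n-1-k$ copies of $\psi$. Sum the inequalities on the curves $C_i$ with weights $a_i$. Then use Cauchy–Schwarz again, together with $\sum a_i\deg L|_{C_i}=(L^n)$. ∎

*Proof of (3)⇒(1).* By Corollary 6.3 we may assume that $K$ is full and that $X$ is normal and integral. Let $\phi\ge v$ be continuous, and let $x\in X^{\rm an}$. We must show that $v(x)\le P(\phi)(x)$. By Lemma 2.1(c), we may enlarge $K$ and assume $x\in X(K)$.

By Theorem A, there are FS metrics $\psi_j\le\phi$ that converge uniformly to $P(\phi)$. Fix an FS metric $\omega$ and apply Lemma 8.2 to $\psi_j$. By (F3),
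$$I_0\le\int(\phi-\psi_j)\,(dd^c\psi_j)^n\longrightarrow0.$$
Hence $I_n\to0$. It follows that
$$v\le P(\phi)\quad\text{at every atom of }(dd^c\omega)^n.\tag{8.1}$$

Choose a finite map $p=(s_0:\dots:s_n):X\to\mathbb P^n$, with $s_i\in H^0(X,mL)$ and $p(x)=0\in\mathbb A^n$. Let $\eta_r$ be the Gauss point of the polydisc of radius $r$, and take
$$\omega=m^{-1}\log\max(r|s_0|,|s_1|,\dots,|s_n|).$$
This metric is induced by an ample model that is finite over a model $\mathbb P^n_{K^\circ}$ with Shilov point $\eta_r$. So every point of $p^{-1}(\eta_r)$ is an atom of $(dd^c\omega)^n$.

Over a full extension, choose a rational point $\xi$ above $\eta_1$. On the line $t\mapsto t\xi$, the Gauss point of radius $r$ lies above $\eta_r$. Let $C$ be the normalization of a component through $x$ of the preimage of this line. It is a curve, finite over the line. Fix a lift of $x$ to $C$, and let $C_r$ be the connected component of $\{|t|\le r\}$ containing it.

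The affinoids $C_r$ shrink to that lift as $r\to0$, and their Shilov points map into $p^{-1}(\eta_r)$. Trivialize $L$ near $x$. The maximum principle on $C_r$ gives points $x_r\in p^{-1}(\eta_r)$ with $x_r\to x$ and $v(x)\le v(x_r)$. By (8.1) and the continuity of $P(\phi)$,
$$v(x)\le\lim_{r\to0}P(\phi)(x_r)=P(\phi)(x).\qquad∎$$

## 9. Proof of Theorem C

Now $K$ is arbitrary, and $X$ is normal and geometrically integral. Fix an FS metric $\theta_0$. Let $\mathcal N$ be the set of FS metrics $\psi$ with $\sup(\psi-\theta_0)=0$. By Theorem 3.2 and Lemma 3.1, every point of a set $\Sigma(f)$ is Harnack.

**Proposition 9.1.** *If $S$ is skeletal, the functions $(\psi-\theta_0)|_S$ with $\psi\in\mathcal N$ form a relatively compact subset of $C^0(S)$.*

*Proof.* By Arzelà–Ascoli, it suffices to prove pointwise boundedness and equicontinuity on each $\Sigma(f)$.

*Boundedness.* Suppose that $x\in\Sigma(f)$, $\psi_j\in\mathcal N$ and $(\psi_j-\theta_0)(x)\to-\infty$. By (3.1), after passing to a subsequence, $\psi_j-\theta_0\le-2^j$ on a fixed neighbourhood $U$ of $x$.

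Cover $X^{\rm an}$ by finitely many affinoids on which $L$ is trivial. On each of them, $\psi_j$ attains its maximum on the finite Shilov boundary. After passing to a further subsequence, $\psi_j-\theta_0$ is therefore bounded below at a fixed point $\xi$.

The psh metric $\sum_{j\ge1}2^{-j}\psi_j$ is then finite at $\xi$ and equal to $-\infty$ on $U$. Over a full extension, rational lifts of $x$ and $\xi$ lie on an irreducible curve. Restriction to its normalization contradicts (F2).

*Equicontinuity.* Restrict $f$ to a finite flat map of degree $d$ between dense Zariski open subsets of $X$ and $\mathbb G_m^n$. Let $e(x)$ be its local degree at $x$.

The section ring of $L$ is finitely generated. After dividing a nonzero rational section of $L$ by a suitable polynomial in $f$, we therefore obtain a rational section $\tau$ such that $s/\tau^m$ is integral over $K[f]$ for all $m$ and all $s\in H^0(X,mL)$. Use $\tau$ as trivialization.

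For $\psi=m^{-1}\max_j(\log|s_j|+\lambda_j)$, the field norm of $\sum Z_js_j/\tau^m$ has the form $\sum N_\beta Z^\beta$ with $N_\beta\in K[f]$. Multiplicativity of weighted Gauss norms gives
$$t_\psi(y):=\sum_{f(x)=y}e(x)\psi(x)=m^{-1}\max_\beta\big(\log|N_\beta(y)|+\beta\cdot\lambda\big).$$
Thus $t_\psi$ is a convex function on the skeleton $\mathbb R^n$. For $\psi\in\mathcal N$, these functions are locally uniformly bounded above and pointwise bounded below. Hence they are equicontinuous.

Fix $y\in\mathbb R^n$ with preimages $x_1,\dots,x_k$, and fix $\varepsilon>0$. By (3.1) and pointwise boundedness, there are disjoint neighbourhoods $U_i$ of the $x_i$ such that $\psi\le\psi(x_i)+\varepsilon$ on $U_i$ for all $\psi\in\mathcal N$.

For $y'\in\mathbb R^n$ near $y$, the fibre over $y'$ lies in $\bigcup U_i$ and has total degree $e(x_i)$ in $U_i$. Also $t_\psi(y)-t_\psi(y')\le\varepsilon$ for all $\psi\in\mathcal N$. Therefore
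$$\sum_i\ \sum_{x'\in U_i,\ f(x')=y'}e(x')\big(\psi(x_i)+\varepsilon-\psi(x')\big)\le(d+1)\varepsilon.$$
Every term is nonnegative. Hence $-d\varepsilon\le\psi(x')-\psi(x_i)\le\varepsilon$, which proves equicontinuity. ∎

*Proof of Theorem C.* Let $S$ be a skeletal set containing the support of $\mu$. On continuous psh metrics, consider
$$\mathcal F(\psi)=E(\psi,\theta_0)-\int(\psi-\theta_0)\,d\mu.$$
This functional is unchanged by adding constants and is continuous for uniform convergence. By Proposition 9.1 it is bounded above. Moreover, it has a maximizing sequence of FS metrics $\psi_j$ that converges uniformly on $S$ to a continuous metric $\chi$ on $L|_S$. After subtracting constants that tend to $0$, we have $\psi_j\le\chi$ on $S$.

Let $u$ be the supremum of all FS metrics that are at most $\chi$ on $S$. By Proposition 9.1, $u$ is bounded above, so $u^*$ is psh by Theorem A. Since $S$ consists of Harnack points, $u^*=u\le\chi$ on $S$.

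For $\varepsilon>0$, Dini's lemma gives an FS metric $\psi\ge u^*$ with $\psi\le\chi+\varepsilon$ on $S$. Then $\psi-\varepsilon\le u$. It follows that $u=u^*$, so $u$ is continuous and psh. Since $u\ge\psi_j$ everywhere and $u\le\chi$ on $S$, the metric $u$ maximizes $\mathcal F$.

For $g\in C^0(X^{\rm an})$ and $t\in\mathbb R$, we have
$$E(P(u+tg),\theta_0)-\int(u+tg-\theta_0)\,d\mu\ \le\ \mathcal F(P(u+tg))\ \le\ \mathcal F(u),$$
with equality at $t=0$. By Theorem A and (F3), the left side is differentiable at $0$. Its derivative must vanish, so
$$\int g\,(dd^cu)^n=\int g\,d\mu.$$
Hence $(dd^cu)^n=\mu$. ∎
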